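\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{Flexibility for the SQG Equation with a H\"older Continuous Active Scalar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct H\"older continuous weak solutions of the unforced inviscid surface quasi-geostrophic equation that do not conserve the $L^2$ norm of the active scalar. The H\"older exponent is $10^{-5}$. These solutions lie above the $L^3$ threshold, so they conserve the Hamiltonian. We prove that every smooth approximate solution with constant Hamiltonian and sufficiently small error stays close, for all time, to an exact H\"older continuous solution. In particular, any two shear flows with the same Hamiltonian can be approximately connected, and a solution can lose an arbitrarily large fraction of its $L^2$ norm. The building blocks are sheared waves that borrow Hamiltonian from the flow and return it elsewhere. They are created and removed by smaller waves of the same kind.
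\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the surface quasi-geostrophic (SQG) equation \cite{CMT}
\begin{equation}\label{sqg}
\partial_t\theta+\dv(u\theta)=0,\qquad u=\nabla^\perp\psi,\qquad \psi=\Lambda^{-1}\theta
\end{equation}
on $\T^2=(\R/2\pi\mathbb Z)^2$, with $\Lambda=(-\Delta)^{1/2}$ and $v^\perp=(-v_2,v_1)$. All active scalars have zero mean. Our solutions have continuous $\theta$ and $u$, and satisfy \eqref{sqg} in the sense of distributions.

\subsection{The two conservation laws and the $L^3$ threshold}

Smooth solutions conserve the Hamiltonian $\cH(\theta)=\frac12\int\theta\psi$ and the norm $\|\theta\|_{L^2}$. For weak solutions, $\cH$ is conserved as soon as $\theta\in L^3_{t,x}$ \cite{IV}. The $L^2$ norm is conserved when $\theta\in C^\alpha$ with $\alpha>1/3$; see \cite{CET,AW}.

The known flexible solutions all lie below the first threshold. Bru\`e, Jin and Nguyen \cite{BJN} obtained flexibility in $C_tL^p$ for $p=\frac43+10^{-5}$ and asked about the range $p<3$. Dai, Giri and Radu \cite{DGR} singled out the problem of violating the second law in a class where the first one holds. They observed that such solutions cannot have compact support in time, which obstructs the available methods. We solve this problem with a small positive H\"older exponent.

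\subsection{Main results}

Throughout, $\alpha=10^{-5}$.

\begin{theorem}[Shadowing]\label{thm:shadow}
Let $\mathcal B\subset C^\infty(\T^2)$ be a bounded set of mean-zero functions and let $\eta>0$. There is $\eta'>0$ with the following property. Suppose that $\tilde\theta$ is smooth on $\T^2\times\R$, that $\tilde\theta(t)\in\mathcal B$ for all $t$, that $\cH(\tilde\theta(t))$ is constant, and that
\[
|\partial_t\tilde\theta+\nabla^\perp\Lambda^{-1}\tilde\theta\cdot\nabla\tilde\theta|\le\eta'.
\]
Then \eqref{sqg} has a weak solution $\theta\in C^\alpha(\T^2\times\R)$ with $\sup_t\|\theta(t)-\tilde\theta(t)\|_{C^\alpha}\le\eta$.
\end{theorem}

\begin{theorem}[Flexibility]\label{thm:flex}
Let $\theta_{\rm start}$ and $\theta_{\rm end}$ be smooth mean-zero functions of $x_2$ with the same Hamiltonian, and let $\eta>0$. There are $t_*>0$ and a weak solution $\theta\in C^\alpha(\T^2\times\R)$ of \eqref{sqg} such that
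\[
\|\theta(t)-\theta_{\rm start}\|_{C^\alpha}\le\eta\quad(t\le0),\qquad
\|\theta(t)-\theta_{\rm end}\|_{C^\alpha}\le\eta\quad(t\ge t_*).
\]
A second $C^\alpha$ solution agrees with $\theta$ for $t\le0$ and remains $\eta$-close to $\theta_{\rm start}$ forever.
\end{theorem}

Equality of the Hamiltonians is necessary, by \cite{IV}. For $\theta_{\rm start}=\cos nx_2$ and $\theta_{\rm end}=n^{-1/2}\cos x_2$, the ratio $\|\theta(t_*)\|_{L^2}^2/\|\theta(0)\|_{L^2}^2$ is as close to $1/n$ as we wish. Thus \emph{H\"older continuous solutions of the unforced SQG equation need not conserve the $L^2$ norm and need not be renormalized}. In particular, this happens in $C_tL^p$ for every $p\le\infty$.

\subsection{Convex integration and previous results}

Convex integration entered fluid mechanics with the work of De Lellis and Sz\'ekelyhidi \cite{DS}. For SQG it was first implemented by Buckmaster, Shkoller and Vicol \cite{BSV}, and then by Isett and Ma \cite{IM}. Isett and Looi \cite{IL} and Dai, Giri and Radu \cite{DGR} reached $\Lambda^{-1}\theta\in C^{1-}$, which is sharp for the conservation of $\cH$. The solutions of \cite{BJN} are built from the moving blocks introduced in \cite{BCK}.

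Compactness methods produce solutions with constant Hamiltonian, but yield only inequalities for the Lebesgue norms \cite{Res,CIN,DY}. For nonuniqueness in the presence of a force, see \cite{MS}. To our knowledge, no unforced solution in $L^3_{t,x}$ with nonconstant $L^2$ norm was known.

Several ideas below come from earlier work. The transient growth of a wave in a shear is the Orr mechanism \cite{Orr}. Shnirelman \cite{Sh} connected parallel Euler flows of equal energy and momentum by a small force. Carrying an energy flux along with the Reynolds stress follows Isett \cite{Is} and De Lellis and Kwon \cite{DK}. Using one direction at a time and averaging in time follows \cite{GR,BCK,BJN}. We also use multiphase geometric optics, as in \cite{Ch}, and the commutator method of geometric control, as in \cite{AS}.

\subsection{Overview of the convex-integration scheme}

\subsubsection*{Errors that do no work}
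A perturbation cannot receive its Hamiltonian from the next stage. We therefore allow only Reynolds stresses whose work is the divergence of a small flux.

\subsubsection*{Pulses}
Place a weak wave in a nearly parallel shear, tilted against it by a large factor $\Gamma$. As the shear turns the wave, its Hamiltonian grows by the factor $\Gamma$ and then decays again. If the wave has a second harmonic, it meanwhile carries Hamiltonian across the streamlines and leaves a permanent change in the shear. We call this event a \emph{pulse}. A long sequence of pulses can convert one sinusoidal shear into another with the same Hamiltonian.

\subsubsection*{The main new difficulty}
The wave of a pulse must itself be created and removed. Doing this directly gains nothing. Instead, we create a low harmonic of its phase, which has a much smaller amplitude, and convert it to higher and higher harmonics. These conversions are performed by a new generation of pulses. Each generation is weaker than the previous one by a fixed power of $\Gamma$. After several thousand generations, direct creation produces an acceptable stress.

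\subsubsection*{The carrier}
The old errors are cancelled by a single wave of nearly constant Hamiltonian density. Many conversions steer its direction. Small modulations of its phase and of its second harmonic supply the required stress and flux.

\subsection{Further directions and open problems}

We do not approach the exponent $1/3$. The $L^2$ norm of our solutions is not shown to be monotone. We also do not know whether Theorem~\ref{thm:flex} extends to arbitrary states of equal Hamiltonian, or whether solutions of this kind arise as vanishing-viscosity limits.

\subsection{Organization of the paper}

Pulses and conversions are constructed in Section~\ref{sec:blocks}. Section~\ref{sec:iter} states the iteration, deduces the theorems and builds the carrier. Section~\ref{sec:est} closes the estimates. Three auxiliary lemmas are proved in the Appendix.

\section{Sheared SQG building blocks}\label{sec:blocks}

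\subsection{Asymptotic notation}

Let $T$ be large and put
\[
h=T^{-10^{-8}},\qquad \lambda=T^{10^4},\qquad k_\star=T^{-5}\lambda,\qquad \omega=\tfrac{1+\sqrt5}2.
\]
We assume that $h^{-1/4}$ is an integer, and work on $\T^2_\lambda=(\R/2\pi\lambda\mathbb Z)^2$. Constants $c,C$ do not depend on $T$. All sizes and durations below lie between $T^{-C}$ and $T^C$.

We write $f=O(w)$ if \emph{every} derivative of $f$, in the variables other than time, is bounded by $C_\epsilon T^\epsilon w$ for every $\epsilon>0$. The constant may depend on the derivative. Functions may depend on auxiliary parameters in a unit cube, and derivatives in these parameters are included. The notation absorbs logarithms of $T$ and the loss of finitely many derivatives. We write $f=O_1(w)$ if $f=O(w_1(t))$ with $\int w_1\,dt\le T^{o(1)}w$. The symbols $\le$ and $\asymp$ keep their pointwise meaning. By interpolation, for constant $w$,
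\begin{equation}\label{interp}
f=O(T^C)\ \text{ and }\ |f|\le T^{o(1)}w\quad\Longrightarrow\quad f=O(w).
\end{equation}

A term is \emph{negligible} if it is $O(T^{-N})$, where $N$ can be made as large as we wish by taking more terms in the finite iterations and expansions below. Equality up to negligible terms is written $\simeq$. A \emph{rule} is a construction carried out separately for each value of the auxiliary parameters. All our constructions are rules.

\begin{lemma}\label{lem:fix}
If a rule satisfies $\mathcal F(v)=O(T^{-c})$ whenever $v=O(1)$, then finitely many iterations give $v=O(T^{-c})$ with $v\simeq\mathcal F(v)$.
\end{lemma}

\begin{proof}
Let $v=O(1)$ and $v'-v=O(\delta)$, with $\delta\le1$. Apply the hypothesis to $v+r\delta^{-1}(v'-v)$, with a new parameter $r\in[0,1]$. The bound on the $r$-derivative gives $\mathcal F(v')-\mathcal F(v)=O(T^{-c}\delta)$.
\end{proof}

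We use the lemma after subtracting a reference value and dividing by a weight. It solves evolution equations on short time intervals up to negligible errors, even if they lose derivatives. It also solves a \emph{chain} $v_{i+1}\simeq v_i+\mathcal F_i(v_i)$, with the first or the last term prescribed, whenever the bounds for the $\mathcal F_i$ add up to $T^{-c}$.

Fix a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$, with $|\chi^{(j)}|\le C_{j,\epsilon}\chi^{1-\epsilon}$. Put
\[
\{f,g\}=\nabla^\perp f\cdot\nabla g,\qquad
\cC R=\nabla^\perp\cdot\dv R,\qquad
\mathcal P=\Delta^{-2}(\nabla\otimes\nabla^\perp+\nabla^\perp\otimes\nabla).
\]
Tensors are symmetric, and $\cC\mathcal Pg=g$ for mean-zero $g$.

\subsection{Frames}

A \emph{frame} is a space $X=\T^2_\lambda\times\T^d$, with coordinates $z=(x,y_1,\dots,y_d)$, together with phases $\phi_1,\dots,\phi_d$. Each $\phi_j$ is an integer linear form in $x$ plus an $O(T^C)$ function of $t$ and of the coordinates preceding $y_j$.

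The successive substitutions $y_j=\phi_j+\varsigma_j$ turn a function on $X$ into a family of functions on $\T^2_\lambda$, indexed by the shifts $\varsigma\in\T^d$. The operators $\nabla$, $d_t$ and $\Lambda^{-1}$ act on each member of this family. Thus $\nabla f=\sum_i\partial_if\,\nabla z_i$ and $\nabla y_j=\nabla\phi_j$. We keep $\partial_t$ for the derivative at fixed $z$, and $O(\cdot)$ refers to the derivatives $\partial_i=\partial/\partial z_i$.

We extend frames by one or two angles at a time, with phases defined on the old frame. The average $\av{\cdot}$ over the new angles commutes with $\nabla$ and $d_t$. A \emph{profile} is a function $\Theta$ with $\av\Theta=0$ that satisfies the hypotheses of Lemma~\ref{lem:wkb}. That lemma gives $\Psi=\mathcal K\Theta\simeq\Lambda^{-1}\Theta$, where $\mathcal K$ is a differential operator in the old coordinates.

A \emph{flow} is a pair of functions $(\bar\theta,\bar\psi)$ on $X$. It need not solve any equation. Set $\bar u=\nabla^\perp\bar\psi$ and $\bar D=d_t+\{\bar\psi,\cdot\}$. Fix a unit vector $e$ and let $e'=-e^\perp$. The flow is \emph{laminar of type $(k,a,\tau)$} if all coordinates satisfy
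\begin{equation}\label{laminar}
\begin{gathered}
\nabla z_i=O(k),\qquad e'\cdot\nabla z_i=O(T^{-1/5}k),\qquad \partial_t\nabla z_i=O(k/\tau),\\
\bar Dz_i=O(1/\tau),\qquad \{z_i,\bar\theta\}=O(k/\tau),\qquad \{z_i,z_j\}=O(k/(a\tau)).
\end{gathered}
\end{equation}

An \emph{admissible perturbation} $\theta'$ is defined piecewise in time, with negligible jumps. On each piece it is a sum of boundedly many profiles on successive extensions of $X$, and $\psi'$ is the sum of the corresponding $\Psi$. We require
\begin{equation}\label{adm}
\bar D\theta'+\{\psi',\bar\theta\}+\{\psi',\theta'\}\simeq\cC R'+\dv J,\qquad
\nabla(\bar u+u'):R'\simeq\dv F',
\end{equation}
where $u'=\nabla^\perp\psi'$, all terms are $O(T^C)$, and the \emph{flux} $J$ does not depend on the new angles. Thus $-\dv J$ is the force exerted on the flow. For a single profile we write
\[
\mathcal N\Theta=\bar D\Theta+\{\Psi,\bar\theta\}+\{\Psi,\Theta\}-\av{\{\Psi,\Theta\}}.
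\]
If $\mathcal N\Theta\simeq0$, then $\Theta$ is admissible with $R'=0$ and $J=\av{\Theta\nabla^\perp\Psi}$.

A construction is \emph{natural} if it is local in $X$, and if its output is locally independent of any angle of $X$ on which the data locally do not depend. The constructions of this section are natural. They use only pointwise operations, derivatives, integration in time, and operations in the new angles.

\subsection{Pulses and cells}

Generations are indexed by $n\le5\cdot10^4$, so that $T_n:=Th^{20n}\ge T^{0.99}$.

\emph{Pulse data of generation $n$} consist of numbers
\[
k\ge T^7,\quad a\le1,\quad T^{-1/80}\le\eps\le h^2,\quad \sigma=ak,\quad \Gamma=\eps^{-2}T_n,\quad \tau=\Gamma/\sigma,
\]
a flow on $X\times[-2\tau,2\tau]$, and a time-independent function $\varrho=O(1)$. On $\{\varrho>0\}$ we assume that the flow is laminar of type $(k,a,\eps^{-2}\tau)$, that some coordinate $z_*$ has $|\nabla z_*|\asymp k$, and that
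\begin{equation}\label{shear}
\nabla^2\bar\psi=S\,e\otimes e+O(\eps^2\sigma),\qquad \nabla\bar\theta=\nu S\,e+O(\eps^2\sigma).
\end{equation}
Here $S=O(\sigma)$ and $\nu=O(1)$ are independent of time, $|S|\asymp\sigma$ and $|\nu|\le C$. Let $\partial_e$ be the vector field $e\cdot\nabla$ on $X$ at time $0$.

\begin{proposition}[Pulse]\label{prop:pulse}
Let $\Pi=O(h\eps^5a^2/k^2)$ be supported in $\{\varrho\ge1\}$. There is an admissible perturbation, supported in $\{\varrho\ge c\}$ and vanishing at $t=\pm2\tau$, with
\begin{equation}\label{pulse}
J=O_1(\eps^4a/k),\qquad -\int\dv J\,dt=\partial_e^2\big(S^{-1}\partial_e\Pi\big)+O(\eps^6a).
\end{equation}
\end{proposition}

A \emph{cell of generation $n$} is an extension of $X$ by two angles, now called $y_1,y_2$. It comes with numbers $k\ge T^7$, $k_0\le T^{-1/5}k$, $a\le\frac14$, $\sigma$ and $\tau_c=T_n/\sigma$, and with a flow on $X$ over a time interval of length at most $h^3\tau_c$. It also has time-independent functions $\varrho=O(1)$ and $W=O(W)$ on $X$, with
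\[
\sigma\le kW\le T^{1.1}\sigma,\qquad W\le a.
\]
On $\{\varrho>0\}$ we assume that the flow is laminar of type $(k,a,\tau_c)$ in the extended frame, that the coordinates of $X$ have gradients $O(k_0)$, and that
\begin{equation}\label{cell}
\begin{gathered}
|\nabla y_1|\asymp k,\qquad \nabla y_2=\omega\nabla y_1+O(T^{-1/5}k),\\
\nabla^2\bar\psi=\bar S\,e\otimes e+O(h^4\sigma),\qquad \nabla\bar\theta=\bar\beta e+O(h^4\sigma).
\end{gathered}
\end{equation}
Here $\bar S,\bar\beta=O(\sigma)$ are independent of time, $|\bar\beta|\le C\sigma$, and either $|\bar S|\asymp\sigma$ or $\bar S\equiv0$. Put $\Omega=\{\varrho\ge1\}$.

\begin{proposition}[Conversion]\label{prop:conv}
Let $0\le A=O(W)$ satisfy $|\bar S|+kA\asymp kW$ on $\{\varrho>0\}$. Let
\[
\Theta_1=A\cos y_1+O(hW),\qquad \Theta_2=\sqrt\omega\,A\cos y_2+O(hW)
\]
be profiles, with $A,\Theta_1,\Theta_2$ supported over $\Omega$. For every $\delta=O(h^{1/5})$ on $X$ there is an admissible perturbation that starts at $(1+\delta)\Theta_1$ and ends at $(1+\delta')\Theta_2$, where $\delta'=\delta+O(h^{1/4})$ is a function on $X$. It lasts at most $Ch^{13/4}\tau_c$, is supported in $\{\varrho\ge c\}$, and has
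\begin{equation}\label{convJ}
J=O_1\big(h^3\tau_ck_0k^{-1}\sup W^2+T^{1/50}a/k\big).
\end{equation}
The same holds with $\Theta_1$ and $\Theta_2$ exchanged, and with the angles translated by $O(1)$ functions on $X$.
\end{proposition}

Cells of generation $n$ use pulses of generation $n+1$ with the same $k$. A pulse of generation $n$ with $k<k_\star$ uses cells of generation $n$ with frequencies at least $T^{1/4}k$. A pulse with $k\ge k_\star$ is \emph{terminal} and uses no cells. We need and prove the propositions only for the descendants of a cell of generation $0$. This tree has depth at most $4\cdot10^4$, and we argue by induction from its leaves.

\subsection{Moves in a cell}

Let $D=\partial_{y_1}+\omega\partial_{y_2}$ and $L=|D|^3$. Since $|m_1+\omega m_2|\ge c/|m|$, the operator $D^{-1}$ preserves $O(\cdot)$ bounds on mean-zero functions. Let $\kappa=e\cdot\nabla y_1$ at the initial time. Let $w=\pm W$ have the sign of $\bar S$, with $w=W$ if $\bar S\equiv0$. We represent a profile by a \emph{state} $U$, and define
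\[
\Theta=wD^2U,\qquad \bar s=\frac{\bar S}{|\kappa|w}\ge0,\qquad s(U)=\bar s+LU,\qquad
\mathcal E(U)=\bar s\av U+\tfrac12\av{ULU}.
\]
Thus $s(U)$ is the normalized shear, and $\mathcal E'(U)V=\av{s(U)V}$. The mean of $U$ is only a bookkeeping variable. All states and controls are supported over $\Omega$.

\begin{lemma}[Move]\label{lem:move}
Let $U,\Phi=O(1)$, with $\|U\|_{C^5_y}\le C$ and $|s(U)|\ge c$ on the support of $\Phi$. There is an admissible perturbation, of duration at most $h^5\tau_c$, leading from $U$ to a state
\[
U+h\,\frac{D\Phi}{s(U)}+O(h^2)
\]
supported over $\Omega$. Its flux is $O_1(h^5\tau_ck_0k^{-1}\sup W^2+T^{1/80}a/k)$.
\end{lemma}

\begin{proof}
Take a dyadic partition of unity $\chi_\mu$, $\mu=1,2,4,\dots$, in the variable $kW/\sigma$. Take also cutoffs $\tilde\chi_\mu$, equal to $1$ on the support of $\chi_\mu$ and supported where $kW\asymp\mu\sigma$. For each $\mu$ that occurs, set
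\begin{equation}\label{zone}
a'=\mu\sigma/k,\qquad \eps=h^2\mu^{-1/100},\qquad N_\mu=\lceil\eps^{-5}\rceil,\qquad
\varrho'=\varrho\,\tilde\chi_\mu\,\chi(|s(U)|/c).
\end{equation}
Then $\eps\ge T^{-1/80}$. A pulse of generation $n+1$ with parameters $(k,a',\eps)$ has $\tau/\tau_c=\eps^{-2}h^{20}/\mu\le\eps^8$. We perform $N_\mu$ such pulses for each $\mu$, one after another. This takes less time than $h^5\tau_c$.

Consider one pulse, starting from $\Theta^-=wD^2U^-$ with $U^-=U+O(h^{1/2})$. Let $\Theta(t)=\Theta^-+O(\eps^3W)$ be a trial profile supported over $\Omega$. Since $\Psi=O(W/k)$, the flow $(\bar\theta+\Theta,\bar\psi+\Psi)$ is laminar of type $(k,a,\tau_c)$, hence of type $(k,a',\eps^{-2}\tau)$.

Let $\kappa_0=\kappa+O(h^3k)$ be the value of $e\cdot\nabla y_1$ at the central time of the pulse. We have $h^4\le\eps^2\mu$ and $T^{-1/5}\le\eps^2$. Hence Lemma~\ref{lem:wkb} gives \eqref{shear} on $\{\varrho'>0\}$, with $\mu\sigma$ in place of $\sigma$ and with
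\[
S=\bar S-|\kappa_0||D|\Theta^-=|\kappa|w\,s(U^-)+O(h^3kW),\qquad \nu S=\bar\beta+\kappa_0D\Theta^-.
\]
Apply Proposition~\ref{prop:pulse} with $\Pi=hN_\mu^{-1}\operatorname{sgn}(\kappa)\kappa^{-2}w^2\chi_\mu\Phi$, obtaining $\theta'$ and $J$. The sum $\Theta+\theta'$ is admissible for the original flow, with flux $\av{\Theta\nabla^\perp\Psi}+\av J$, provided that
\begin{equation}\label{prof}
\mathcal N\Theta\simeq-\dv(J-\av J).
\end{equation}

By \eqref{laminar}, $\mathcal N\Theta=\partial_t\Theta+O(W/\tau_c)$. By \eqref{pulse}, $\dv J=O_1(\eps^4a')$, and it is supported where $W\asymp a'$. So the integrated form of \eqref{prof} maps $\Theta^-+O(\eps^3W)$ into $\Theta^-+O(\eps^4W)$.

This map also preserves the support. Outside $\Omega$ all the pulse data are independent of $(y_1,y_2)$, so $J=\av J$ there by naturality. Lemma~\ref{lem:fix} therefore solves \eqref{prof}.

We have $\partial_e=\kappa D+O(h^3k)$ and $\eps^6\le h^2\eps^5$. Hence \eqref{pulse} shows that the pulse adds
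\[
hN_\mu^{-1}\Big(\chi_\mu\frac{D\Phi}{s(U^-)}+O(h)\Big)
\]
to the state. These increments form a chain of total size $O(h)$. All the states are thus $U+O(h)$, and summing proves the formula. The bound on the flux follows from Lemma~\ref{lem:wkb} and $N_\mu\eps^4\le2T^{1/80}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:conv}}

Moves cannot act near the zeros of the shear. The nonlocality of $L$ removes this restriction.

Let $\mathcal S$ be a fixed compact set of trigonometric polynomials of degree at most two. Assume that they are all positive on $\{y_1=0\}$, or all positive on $\{y_2=0\}$.

\begin{lemma}[Exact step]\label{lem:step}
Let $U_*=O(1)$ be a mean-zero state with $s_*=s(U_*)\in\mathcal S$ over $\{\varrho>0\}$. Let $U,U'=U_*+O(h^{1/5})$ satisfy $\mathcal E(U')=\mathcal E(U)+O(h)$. Then $Ch^{-3/2}$ moves lead from $U$ to $(1+\delta)U'+\delta$, up to a negligible error, where $\delta=O(h^{1/2})$ is a function on $X$.
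\end{lemma}

\begin{proof}
Take $p,q_i,r_0,c$ and the shears $s_{i,r}$ from Lemma~\ref{lem:lin}, and put $q_0=0$. Choose $c_1>0$ such that every constant in $\mathcal S$ exceeds $2c_1$. Let $\gamma=\gamma(s_*)\in[0,1]$ be smooth, equal to $0$ if $\min s_*\ge2c_1$ and to $1$ if $\min s_*\le c_1$. Then $\gamma=0$ outside $\Omega$. For small $r_0$ and $c$, all the $s_{i,r}$ exceed $2c$ on $\T^2$ whenever $\gamma<1$.

\emph{Step 1: commutators.} Write $X_\Phi=D\Phi/s$, a function of the state. A chain of $h^{-1/2}$ moves with control $\Phi$ adds
\[
h^{1/2}X_\Phi+\tfrac h2X_\Phi'X_\Phi+O(h^{3/2}).
\]
Since $X_\Phi'V=-X_\Phi LV/s$, four such chains with controls $\Phi,G,-\Phi,-G$ add
\[
h\,s^{-1}(X_\Phi LX_G-X_GLX_\Phi)+O(h^{3/2}).
\]

Suppose that the current shear is $s=s_{i,r}+O(h^{1/10})$. Let $\varphi=O(1)$ have zero mean and be supported over $\Omega$, in $\{|s_{i,r}|\ge c\}$. Take the controls in \eqref{lin} for $s_{i,r}$, and replace them by
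\[
\gamma^2\Phi_0+(1-\gamma^2)D^{-1}\varphi,\qquad \gamma\Phi_j,\qquad \gamma G_j.
\]
They still satisfy \eqref{lin}, and they vanish outside $\Omega$. With $s$ in place of $s_{i,r}$, the identity has a mean-zero error $O(h^{1/10})$, supported in the same set. Four linear corrections reduce it to $O(h^{1/2})$. Thus $Ch^{-1/2}$ moves add $h\varphi/s+O(h^{3/2})$ to the state.

\emph{Step 2: translations.} Since $\av{sp}\ge c$, the pair $(U\bmod p,\ \mathcal E(U))$ gives smooth local coordinates on states. Given $V=O(1)$, apply Step~1 with
\[
\varphi=s\Big(V-p\,\frac{\av{sV}}{\av{sp}}\Big).
\]
This adds $(hV,0)+O(h^{3/2})$ to the coordinates. A chain of $h^{-1}$ such steps adds $(V,0)+O(h^{1/2})$, provided that the conditions of Step~1 hold along the way.

\emph{Step 3: exactness.} Put $s_i=s_{i,\gamma r_0}$, with $s_0=s_*$, and
\[
\chi_i=\frac{\chi(|s_i|/2c)}{\sum_j\chi(|s_j|/2c)}.
\]
The denominator is at least $1$ by Lemma~\ref{lem:lin}(a). Given $V=O(h^{1/5})$, we translate by $\gamma r_0q_i$, then by $\chi_iV$, then by $-\gamma r_0q_i$, for each $i$ in turn. The conditions of Step~1 hold throughout. The final state $U_V$ satisfies
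\[
U_V=U+V+\mathcal F(V)\bmod p,\qquad \mathcal F(V)=O(h^{1/2}),\qquad \mathcal E(U_V)=\mathcal E(U')+O(h^{1/2}).
\]

The $\delta$-derivative of $\mathcal E((1+\delta)U'+\delta)$ at $0$ is $\bar s+\av{U_*LU_*}+o(1)\ge c$. So there is $\delta(V)=O(h^{1/2})$ for which this energy equals $\mathcal E(U_V)$. Lemma~\ref{lem:fix} solves
\[
V\simeq(1+\delta(V))U'+\delta(V)-U-\mathcal F(V).
\]
For this $V$, the state $U_V$ has the same coordinates as the target, up to a negligible error.
\end{proof}

To prove the proposition, shift both angles by $\pi$ where $w>0$. The leading parts of $\Theta_1$ and $\Theta_2$ then have shears $\bar s+(A/W)P$, with $P=\cos y_1$ and $P=\omega^{3/2}\cos y_2$. In both cases $\av{PL^{-1}P}=\frac12$. Join them by the polygonal path through
\[
\cos y_1,\qquad 2\cos y_1+\cos2y_1,\qquad 2\cos y_2+\cos2y_2,\qquad \cos y_2,
\]
normalized so that $\av{PL^{-1}P}=\frac12$. The function $2\cos y+\cos2y$ equals $3$ at $0$ and has minimum $-\frac32$. Hence $P>0$ on $\{y_1=0\}$ along the first half of the path, and on $\{y_2=0\}$ along the second half. Also $\bar s+A/W\asymp1$.

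Sample the path at about $h^{-1/4}$ points, obtaining states $U_i=(A/W)L^{-1}P_i$. Replace the first and last by the mean-zero states of $\Theta_1$ and $\Theta_2$. After discarding additive constants, Lemma~\ref{lem:step} leads from $(1+\delta_i)U_i$ to $(1+\delta_{i+1})U_{i+1}$, with $\delta_{i+1}=\delta_i+O(h^{1/2})$. This is a chain of total size $O(h^{1/4})$. It uses $Ch^{-7/4}$ moves, which gives the duration and \eqref{convJ}.

The path can be traversed in either direction. The statement of Lemma~\ref{lem:move} is invariant under $O(1)$ translations of the angles. This proves the last assertion. \qed

\subsection{Proof of Proposition~\ref{prop:pulse}}

\emph{Step 1: the phase.} Choose $\mathsf n\in\mathbb Z^2$ with $|\mathsf n/T-e'|\le1/T$. Lemma~\ref{lem:fix} solves
\[
\bar D\zeta\simeq0,\qquad \zeta|_{t=0}=\mathsf n\cdot x/T
\]
on $\{\varrho>0\}$. We cut off the periodic part of $\zeta$ outside the region where it is used.

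The Jacobi identity gives $\bar D\{\zeta,z_i\}\simeq\sum_j\{\zeta,z_j\}\partial_j(\bar Dz_i)$. The coefficients are $O(\eps^2/\tau)$. Starting from the bound $O(T^C)$ and inserting it repeatedly, we obtain
\begin{equation}\label{Z}
\{\zeta,z_i\}=\partial_ez_i+O(\eps^2k).
\end{equation}

Put $\xi=\nabla z_*$ and write $\nabla\zeta=g\xi+v$ with $v\perp\xi$. Then
\[
v=-\{\zeta,z_*\}\,\xi^\perp/|\xi|^2=e'+O(\eps^2).
\]
Let $M_{ij}=-\partial_{x_i}\bar u_j$, so that $M=S\,e\otimes e'+O(\eps^2\sigma)$. We have $\bar D\nabla\zeta\simeq M\nabla\zeta$ and $\bar D\xi=M\xi+r$, where $r=\nabla\bar Dz_*=O(\eps^2k/\tau)$. Consequently
\[
|\xi|^2\bar Dg\simeq(M+M^{\mathsf T})v\cdot\xi+v\cdot r-g\,\xi\cdot r.
\]
The same iteration gives $g\,\partial_ez_*=St+O(\eps^2\ell)$, where $\ell=\sqrt{1+S^2t^2}$. Together with \eqref{laminar}, this yields
\begin{equation}\label{zeta}
\begin{gathered}
\nabla\zeta=e'+St\,e+O(\eps^2\ell),\qquad e'\cdot\nabla\zeta=O(T^{-1/5}\Gamma),\\
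\partial_t\nabla\zeta=O(\sigma),\qquad \{\zeta,\bar\theta\}=\nu S+O(\eps^2\sigma).
\end{gathered}
\end{equation}

Let $K_j$ be $T$ times the $j$th Fibonacci number. Choose $j_1$ with $K_*:=K_{j_1}\asymp\eps^{-2}k$, and put
\[
k_j=K_j\Gamma,\qquad A_j=\omega^{(j-j_1)/2}\eps a,\qquad W_j=A_j\chi(\varrho)+\sigma/k_j.
\]
The choice of $\chi$ gives $W_j=O(W_j)$.

\emph{Step 2: the free wave.} On $[-\tau,\tau]$ add the angle $y$ with phase $K_*\zeta$. Write $P=|\partial_y|^{-1}\Theta$. For $\Theta=O(W_{j_1})$, Lemma~\ref{lem:wkb}, \eqref{Z} and \eqref{zeta} give
\begin{equation}\label{free}
\mathcal N\Theta=\partial_t\Theta+\frac{\nu S}\ell P_y+\frac{P_y}\ell\,\partial_e\Theta-\Theta_y\,\partial_e\frac P\ell+O\Big(\frac{\eps^2\sigma}\ell W_{j_1}\Big).
\end{equation}
The quadratic terms are $O(\eps\sigma W_{j_1}/\ell)$, and $\int\sigma\ell^{-1}dt\le C\log T$. The first two terms generate multiplication of the $m$th Fourier mode by $e^{-i\operatorname{sgn}(m)\vartheta}$, where $\vartheta=\nu\operatorname{arsinh}(St)=O(1)$.

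Let $b=O(h)$ be supported in $\{\varrho\ge1\}$. Duhamel's formula and Lemma~\ref{lem:fix} give a solution of $\mathcal N\Theta\simeq0$, supported in $\{\varrho\ge\frac12\}$, with
\begin{equation}\label{wave}
\Theta=\eps a\chi(\varrho)\big(\cos(y-\vartheta)+b\sin(2y-\vartheta)\big)+O(\eps W_{j_1}).
\end{equation}

\emph{Step 3: its force.} By Lemma~\ref{lem:wkb}, $J=\av{\Theta\nabla^\perp\Psi}=O(k\eps^2a^2/(K_*\ell))$, which is $O_1(\eps^4a/k)$. Moreover,
\[
\dv J=K_*\big\{\zeta,\av{\Theta\Psi_y}\big\}+\sum_{i,j}\{z_i,z_j\}\av{\partial_i\Psi\,\partial_j\Theta},
\]
and the last sum is $O_1(\eps^6a)$. Put $\mathsf a=\frac12\av{\Theta P}$. Formula \eqref{wkb} gives
\[
\av{\Theta\Psi_y}=-\dv\frac{\mathsf a\nabla y}{|\nabla y|^3}+O\Big(\frac{k^2\eps^2a^2}{|\nabla y|^3}\Big).
\]
Therefore
\[
-\dv J=K_*^{-1}\partial_e^2\big(\mathsf a\,St\,\ell^{-3}\big)+O_1(\eps^6a).
\]

Multiply \eqref{free} by $P$ and average. With $B=\av{\Theta PP_y}$, we find
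\[
\partial_t\mathsf a=-\ell\,\partial_e(B/\ell^2)+O(\eps^4a^2\sigma/\ell),\qquad
B=-\tfrac18(\eps a)^3b\cos\vartheta+O(\eps^4a^3).
\]
The formula for $B$ follows from \eqref{wave} and $B=\av{(\Theta-P)PP_y}$. Since $St\,\ell^{-3}=-S^{-1}\partial_t\ell^{-1}$ and $\Gamma^{-1}\le\eps^2$, integration by parts gives
\[
\int_{-\tau}^\tau\mathsf a\,St\,\ell^{-3}dt=-S^{-1}\partial_e\int_{-\tau}^\tau B\ell^{-2}dt+O(\eps^4a^2/\sigma).
\]
Finally,
\[
\int_\R\frac{\cos(\nu\operatorname{arsinh}r)}{1+r^2}\,dr=\frac\pi{\cosh(\pi\nu/2)}.
\]
Thus the interval $[-\tau,\tau]$ contributes \eqref{pulse} with
\[
\Pi=\frac{\pi(\eps a)^3\,b}{8K_*|S|\cosh(\pi\nu/2)}.
\]
We define $b$ by this identity. Since $|\nu|\le C$, we have $b=O(h)$.

It remains to create $\Theta(-\tau)$ and remove $\Theta(\tau)$ with flux $O_1(\eps^6a/k)$.

\emph{Step 4: the case $k<k_\star$.} Let $j_0$ be the largest index with $A_jk_j\le h\sigma$. Then $(k_{j_0}/k)^{3/2}\asymp h\eps^{-2}\Gamma^{1/2}$, so
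\begin{equation}\label{freq}
T^{1/4}k\le k_j\le T^2k\qquad(j_0\le j\le j_1).
\end{equation}
For $j_0\le j<j_1$ and $\tau\le|t|\le2\tau$, the phases $(K_j\zeta,K_{j+1}\zeta)$ form a cell of generation $n$. Its frequency is $k_j$ and its weight is $W_j$. It has $k_0=k$, $\tau_c=\eps^2\tau$, $\bar S=S$, and $2\varrho$ in place of $\varrho$. Indeed, \eqref{laminar} and \eqref{cell} follow from \eqref{shear}, \eqref{Z} and \eqref{zeta}, while $k_jW_j\le C\sigma\Gamma/\eps\le T^{1.1}\sigma$.

Apply Proposition~\ref{prop:conv} in these cells successively, with $A=A_j\chi(\varrho)$, finishing at time $-\tau$. In the first cell take $\Theta_1=0$, which is allowed because $A_{j_0}\le hW_{j_0}$. In the last take $\Theta_2=\Theta(-\tau)$, with $y_2$ translated by $\vartheta(-\tau)$. All other profiles are the exact cosines. The functions $\delta$ form a chain of total size $O(h^{1/4})$, and we prescribe its \emph{last} value to be zero. This creates $\Theta(-\tau)$ from zero.

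After time $\tau$, run through the cells in the opposite order, from $\Theta(\tau)$ to the zero profile.

We have $W_j^2/k_j\le Ch^{-2}\eps^4a^2/(\Gamma k)$. So \eqref{convJ} bounds the flux by $O_1(h\eps^6a/k+T^{-1/5}a/k)$, which is $O_1(\eps^6a/k)$.

\emph{Step 5: the case $k\ge k_\star$.} On two intervals of length $\eps^2\tau$, interpolate linearly between zero and $\Theta(\pm\tau)$. There $\mathcal N\Theta=O(a/(\eps\tau))$. Let $R_1\simeq\mathcal P\mathcal N\Theta$ be given by Lemma~\ref{lem:wkb}, and put
\[
R'=R_1+R_2,\qquad R_2=-\frac{\av{\nabla u':R_1}}{\nabla\bar u:Y}\,Y,\qquad Y=e\otimes e'+e'\otimes e.
\]
The denominator is $-S+O(\eps^2\sigma)$. By construction, $\nabla(\bar u+u'):R'$ has zero mean in $y$. Applying Lemma~\ref{lem:wkb} to $\nabla\Delta^{-1}$ therefore gives $F'$.

Since $k_{j_1}\asymp\eps^{-2}\Gamma k$, we obtain
\begin{equation}\label{leaf}
R_1,\ R_2,\ F'=O\big((\eps a)^2/(\Gamma^2k)\big).
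\end{equation}
Now \eqref{adm} holds with $J=\av{\Theta\nabla^\perp\Psi}+(\dv R_2)^\perp=O_1(\eps^6a/k)$. \qed

Terminal pulses are the only source of the errors $R'$ and $F'$.

\section{Convex-integration iteration}\label{sec:iter}

\subsection{The SQG--Reynolds system and the iteration statement}

A \emph{$T$-subsolution} on $\T^2\times\R$ is a triple $(\theta,R,F)$ of trigonometric polynomials in $x$, of degree at most $\lambda=T^{10^4}$. We require that $\theta$ be Lipschitz and $R,F$ measurable in time, and that
\begin{equation}\label{sub}
\partial_t\theta+u\cdot\nabla\theta=\cC R,\qquad \nabla u:R=\dv F,\qquad |R|+|F|\le T^{-12}\lambda^{-1}.
\end{equation}
Since $\int\psi\,\cC R=\int\nabla u:R$, a subsolution has constant Hamiltonian.

\begin{proposition}[Iteration step]\label{prop:iter}
Let $T$ exceed an absolute constant. For every $T$-subsolution with $|\theta|\le2$ there is a $T^2$-subsolution with $|\theta^+-\theta|\le T^{-1/2}$. On each interval $T^{-2}\lambda^{-1}[j,j+1]$, $j\in\mathbb Z$, it depends only on the restriction of $(\theta,R,F)$ to that interval.
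\end{proposition}

\subsection{Proofs of Theorems~\ref{thm:shadow} and \ref{thm:flex}}

By the symmetry $\theta\mapsto c\,\theta(x,ct)$, assume that $|\tilde\theta|\le1$. If $\cH(\tilde\theta)$ is below a threshold depending on $\mathcal B$ and $\eta$, then $\theta=0$ will do. Otherwise, choose $T$ large and then $\eta'$ small. Lemma~\ref{lem:trunc} below, with zero stress and flux, gives a $T$-subsolution $\theta_0$ that is $\eta/2$-close to $\tilde\theta$ in $L^\infty_tC^\alpha_x$.

Iterate Proposition~\ref{prop:iter} with $T^{(q)}=T^{2^q}$. By Bernstein's inequality and the equation, $\theta_q$ and $\theta_{q+1}$ have space-time Lipschitz constants at most $(T^{(q)})^{20001}$. Hence
\[
\|\theta_{q+1}-\theta_q\|_{C^\alpha(\T^2\times\R)}\le(T^{(q)})^{-1/4}.
\]
The bound $|\theta_q|\le2$ persists, and $\theta_q$ converges in $C^\alpha$. The velocities converge uniformly and $R_q\to0$, so the limit solves \eqref{sqg}. This proves Theorem~\ref{thm:shadow}.

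Every function of $x_2$ is a steady state. Join $\theta_{\rm start}$ to $\theta_{\rm end}$ by a smooth path of such functions with constant Hamiltonian. Let $\tilde\theta$ rest until $t=1$ and then follow this path slowly. Apply the construction above to $\tilde\theta$ and to the constant path, with the same large $T$. By the locality in Proposition~\ref{prop:iter}, the two solutions agree for $t\le0$. This proves Theorem~\ref{thm:flex}. \qed

\subsection{The carrier wave}

We begin the proof of Proposition~\ref{prop:iter}. Dilate space and time by $\lambda$. On $\T^2_\lambda$ we then have $\theta,u,\partial_t\nabla u=O(1)$ and $R,F=O(T^{-12})$. Put
\[
a=T^{-1},\qquad K=T^7,\qquad \tau_0=T^{-2},\qquad \beta=T^{-1/4},\qquad E_0=\frac{a^2}{4K}.
\]
We work on the window $[0,\tau_0]$. The new scalar will equal $\theta+a\cos Kx_1$ at both ends, so that different windows fit together.

Take a trial mean $\bar\theta=\theta+\cC\cI$, with $\cI=O(E_0)$ traceless, and let $\bar\psi=\Lambda^{-1}\bar\theta$. Let $\xi$ range over $(1,0),(0,1),(1,1),(1,-1)$, and put $\hat\xi=\xi/|\xi|$. The controls are functions of $x$:
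\[
r_{(1,0)},\ r_{(1,1)}=O(T^{-1/3}),\qquad b_{(1,0)},\ b_{(0,1)}=O(T^{-7/8}).
\]
The other $r_\xi$ and $b_\xi$ are zero. Consider the sixteen phases
\begin{equation}\label{stations}
K\big(\xi\cdot x\pm\beta(1+r_\xi)f(\xi^\perp\cdot x)\big),\qquad f\in\{\sin,\cos\}.
\end{equation}
List them in some order, and put $Kx_1$ at both ends of the list. Interpolate linearly between consecutive entries in $T$ steps. After each phase other than the last, insert $\omega$ times that phase. Round all linear parts to integer vectors. Transport these phases by $\bar u$, with data at time $0$, except for the last one, which has its data at time $\tau_0$. Their gradients change by $O(K\tau_0)$.

Two consecutive phases, suitably ordered, satisfy $\nabla y_2=\omega\nabla y_1+O(K/T)$. Hence $\{y_1,y_2\}=O(K^2/T)$. They form a cell of generation $0$ with
\[
k=K,\quad k_0=1,\quad W=a,\quad \sigma=aK,\quad \tau_c=T^{-5},\quad \varrho=1,\quad \bar S=\bar\beta=0,
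\]
and with $e$ the direction of a linear part.

Start from $a\cos y$ with the first phase, and pass through the list using Proposition~\ref{prop:conv}. The target of each conversion is a multiple $A(x)$ of $\cos y+b\sin2y$. Here $b=b_\xi$ for the phases \eqref{stations}, and $b=0$ otherwise. The conversions take total time at most $CT^{-4}$.

Divide the remaining time equally among the sixteen phases \eqref{stations}. During these \emph{stations} we solve $\mathcal N\Theta\simeq0$. There $\mathcal N\Theta=\partial_t\Theta+O(a)$, so the profile changes by $O(a\tau_0)$. To justify the composition of so many conversions, we need to control the amplitude.

\subsection{The Hamiltonian balance}

For a scalar $f$ let $\Upsilon_f=e^{-x_3\Lambda}\Lambda^{-1}f$, which is harmonic in $x_3>0$, and put
\[
\mathsf M(f)=\int_0^\infty\nabla\Upsilon_f\otimes\nabla\Upsilon_f\,dx_3.
\]
Integration by parts in $x_3$ shows that $\dv\mathsf M(f)+f\nabla\Lambda^{-1}f$ is a gradient. Hence $\cC\mathsf M(f)=\{\Lambda^{-1}f,f\}$.

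Let $\theta'$ be the perturbation during a conversion or a station, with its negligible spatial mean removed. Write $\Upsilon=\Upsilon_{\theta'}$, and let $\E$ be the average over all angles. Define
\[
E=\tfrac12\E\int_0^\infty\big(|\nabla\Upsilon|^2+|\partial_3\Upsilon|^2\big)dx_3,\qquad \Sigma=\E\big(R'-\mathsf M(\theta')\big).
\]

\begin{lemma}\label{lem:bal}
There is $G=O(aE_0)$ such that
\begin{equation}\label{bal}
\dv J\simeq-\cC\Sigma,\qquad \bar DE\simeq-\nabla\bar u:\Sigma+\dv G,\qquad E,\Sigma=O(E_0).
\end{equation}
Between conversions, $E=\mathsf e+O(E_0/K)$, where $\mathsf e=\av{\Theta|\partial_y|^{-1}\Theta}/(2|\nabla y|)$. During a station,
\begin{equation}\label{lead}
\Sigma=-E\,\frac{\nabla y\otimes\nabla y}{|\nabla y|^2}+O(E_0/K),\qquad
G=\frac{A^3b}8\frac{\nabla^\perp y}{|\nabla y|^2}+O(aE_0\tau_0).
\end{equation}
\end{lemma}

\begin{proof}
Averaging \eqref{adm} gives the first identity. The field $\bar D(\nabla\Upsilon,\partial_3\Upsilon)$ has three-dimensional divergence $\nabla\bar u:\nabla^2\Upsilon$. Its third component at $x_3=0$ is $-\bar D\theta'$. Integrating by parts, we get
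\[
\bar DE=\E(\psi'\bar D\theta')+\nabla\bar u:\E\mathsf M(\theta')+\dv G_1,
\]
up to negligible terms, where
\[
G_1=\E\int_0^\infty\Upsilon\big(\bar D\nabla\Upsilon-(\nabla\Upsilon\cdot\nabla)\bar u\big)dx_3.
\]
Insert both identities of \eqref{adm}, and use $\E\psi'=0$. This gives the balance with
\[
G=G_1+\E\big(-\psi'\theta'u'+\tfrac12\psi'^2\nabla^\perp\bar\theta+F'-R'u'-\psi'(\dv R')^\perp\big).
\]

By Lemma~\ref{lem:wkb}, $E$, $\Sigma$ and $G$ are $O(T^C)$. In view of \eqref{interp}, pointwise bounds suffice. Lemma~\ref{lem:size} below, which concerns only the parameters of Section~\ref{sec:blocks}, shows that all profiles are $O(a)$ and that $R',\nabla R',F'=O(T^{-40})$. Hence $K\Upsilon$, $\nabla\Upsilon$ and $\partial_3\Upsilon$ are $O(a(1+Kx_3)^{-2})$. This bounds every term except the one containing $\bar D\nabla\Upsilon$.

The operator $\mathcal T=\nabla\Lambda^{-1}e^{-x_3\Lambda}$ has the Euclidean kernel $cx(|x|^2+x_3^2)^{-3/2}$. So the norms of $\mathcal T$ and $[\bar u\cdot\nabla,\mathcal T]$ on $L^\infty(\T^2_\lambda)$ are at most $T^{o(1)}(1+|\log x_3|)$. The norm of $\mathcal T\dv$ is at most $C/x_3$. By \eqref{adm}, $\bar D\theta'=O(a)+\dv V$ with $V=O(a^2)$. Therefore
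\[
|\bar D\nabla\Upsilon|\le T^{o(1)}(1+|\log x_3|)\big(a+\min(a^2/x_3,T^C)\big),
\]
and $G_1=O(a^3/K)$.

During a station, $R'=0$ and $\bar D\theta'=O(a)$, so $G_1=O(a^2/K^2)$. The remaining formulas follow from the leading term of \eqref{wkb} and the computation of $B$ in the proof of Proposition~\ref{prop:pulse}.
\end{proof}

Describe the amplitude after each conversion by $\mathsf e$. By Lemma~\ref{lem:bal}, consecutive values differ by $O(E_0(\Delta t+K^{-1}))$, where $\Delta t$ is the elapsed time. They form a chain of total size $O(E_0\tau_0)$. Lemma~\ref{lem:fix} now defines the carrier on the whole window, with
\begin{equation}\label{E}
E=E_0+O(E_0\tau_0).
\end{equation}

\subsection{Cancellation of the old errors}

The sum $\bar\theta+\theta'$ solves the SQG--Reynolds equation with stress $R'$ if $\bar D\bar\theta\simeq\cC\Sigma$. Writing ${}^\circ$ for the traceless part, it suffices to solve
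\begin{equation}\label{mean}
\partial_t\cI\simeq\big(\Sigma-R-\mathsf M(\bar\theta)+\mathsf M(\theta)\big)^\circ,\qquad \cI(0)=0.
\end{equation}
If $\cI=O(\iota)$ with $\iota\le1$, then $\nabla\Upsilon_{\cC\cI}=O(\iota(1+x_3)^{-2})$, and so $\mathsf M(\bar\theta)-\mathsf M(\theta)=O(\iota)$. Lemma~\ref{lem:fix} solves \eqref{mean}, with $\cI=O(E_0\tau_0)$. We now choose the controls so that $\cI(\tau_0)\simeq0$ and $E(\tau_0)\simeq E_0$.

For fixed $\xi$, sum $\nabla y\otimes\nabla y/|\nabla y|^2$ over the four phases \eqref{stations}. The odd powers of $\beta$ cancel, and the result is
\[
4\hat\xi\otimes\hat\xi-4\beta^2(1+2r_\xi)(\hat\xi\otimes\hat\xi)^\circ+O(\beta^2T^{-2/3}+\beta^4+\tau_0).
\]
Since $\sum_\xi(\hat\xi\otimes\hat\xi)^\circ=0$, formulas \eqref{lead}--\eqref{mean} give
\begin{equation}\label{out1}
\cI(\tau_0)=\tfrac12E_0\tau_0\beta^2\Big(\sum_\xi r_\xi(\hat\xi\otimes\hat\xi)^\circ+O(T^{-1/2})\Big).
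\end{equation}

Put $\tilde\cI(t)=\cI(t)-(t/\tau_0)\cI(\tau_0)$. With $Q$ as in Lemma~\ref{lem:div}, define
\[
\mathcal G=\int_0^{\tau_0}\big(G-(E-E_0)\bar u-F\big)dt-\nabla\Delta^{-1}Q[\tilde\cI].
\]
By that lemma and \eqref{E}, all terms other than $G$ contribute $O(E_0\tau_0^2)$. When $|\xi|=1$ we have $A=a(1+O(\beta))$. So \eqref{lead} gives
\begin{equation}\label{out2}
\mathcal G=\tfrac18aE_0\tau_0\Big(\sum_\xi b_\xi\xi^\perp+O(T^{-1})\Big).
\end{equation}

The linear parts of \eqref{out1} and \eqref{out2} are invertible. The errors are smaller, by a power of $T$, than the sizes allowed for the controls. Lemma~\ref{lem:fix} therefore provides controls with $\cI(\tau_0)\simeq0$ and $\mathcal G\simeq0$.

For these controls, \eqref{mean} and $\nabla u:R=\dv F$ give
\[
Q[\tilde\cI]\simeq\int_0^{\tau_0}(\nabla\bar u:\Sigma-\dv F)\,dt.
\]
Integrating \eqref{bal}, we conclude that $E(\tau_0)-E_0\simeq\dv\mathcal G\simeq0$.

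The final profile is $A(x)\cos y$ with phase $Kx_1$, and $E$ is a quadratic form in $A$. If $A-a=O(\iota)$, then
\[
E(\tau_0)-E_0=\frac{(A-a)(A+a)}{4K}+O(\iota a/K^2).
\]
Repeated use of this identity gives $A\simeq a$.

Set all shifts equal to zero. Then $\theta^*=\bar\theta+\theta'$ is a function on $\T^2_\lambda$, and $\theta^*\simeq\theta+a\cos Kx_1$ at both ends of the window. A negligible correction, piecewise linear in time, removes all jumps and makes these two equalities exact.

\section{Perturbation and Reynolds-stress estimates}\label{sec:est}

\subsection{Parameter compatibility}

\begin{lemma}\label{lem:size}
In the tree issuing from a cell of the carrier, all profiles are $O(T^{-1})$, and all phase gradients are $O(T^4k_\star)$ on their supports. Moreover, $R',F'=O(T^{-50}/k_\star)$.
\end{lemma}

\begin{proof}
Consider a pulse with parameters $(k,a,\eps)$. Let $(k_j,a',\eps')$ be the parameters of a pulse used in its $j$th cell, in the zone $\mu$ of \eqref{zone}. Put $\mu_*=\Gamma/\eps$. Then $\mu\le C\mu_*$, and
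\[
\mu\sigma\le Ck_jW_j\le Ch^{-1}A_jk_j\le Ch^{-1}\sigma\mu_*(k_j/k_{j_1})^{3/2},\qquad
\frac\sigma{k_{j_1}}\asymp\frac{\eps a}{\mu_*}.
\]
It follows that $a'=\mu\sigma/k_j\le Ch^{-2/3}\eps a(\mu/\mu_*)^{1/3}$. Since $\eps'=h^2\mu^{-1/100}$,
\[
\eps'a'\le Ch^{4/3}\mu_*^{-1/100}\eps a\le T^{-1/200}\eps a.
\]
The profiles of a pulse are $O(\eps a)$, and $\eps a\le T^{-1}$ in generation $1$.

By \eqref{freq}, a pulse of generation $n$ has $k\le T^{2n+5}$. A terminal pulse therefore has $n\ge4995$, and so $\eps a\le T^{-25}$. It also has $k\le T^2k_\star$, and hence $k_{j_1}\le T^4k_\star$. Now use \eqref{leaf}.
\end{proof}

\subsection{The new subsolution}

\begin{lemma}\label{lem:trunc}
Let $\theta^*,R^*,F^*$ on $\T^2\times\R$ have $j$th spatial derivatives bounded by $C_j(T^{-1/8}\lambda)^j$, with $|R^*|+|F^*|\le T^{-13}\lambda^{-1}$. Suppose that the two equations in \eqref{sub} hold up to errors bounded by $T^{-N}$. Suppose also that $|\cH(\theta^*(t))-\cH_0|\le T^{-N}$ for a constant $\cH_0\ge\lambda^{-1}$.

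If $N$ exceeds an absolute constant and $T$ is large, there is a $T$-subsolution with $\|\theta-\theta^*\|_{L^\infty_tC^1_x}\le T^{-1}$. The construction is local in time.
\end{lemma}

\begin{proof}
Let $P$ be a smooth Fourier cutoff to frequencies at most $\lambda/4$. It changes $\theta^*,R^*,F^*$ by less than any power of $T$, in every $C^j$. So the truncated triple satisfies both equations up to $\lambda^CT^{-N}$. Testing with the stream function gives $|\frac d{dt}\cH(P\theta^*)|\le\lambda^CT^{-N}$.

Put $\theta=(\cH_0/\cH(P\theta^*))^{1/2}P\theta^*$. Then $\partial_t\theta+u\cdot\nabla\theta=\cC PR^*+g$, where $g$ has zero mean and $|g|\le\lambda^CT^{-N}$. Let $R=PR^*+\mathcal Pg$.

The function $g_1=\nabla u:R-\dv PF^*$ obeys the same kind of bound. It has zero mean because $\cH(\theta)$ is constant. Take $F=PF^*+\nabla\Delta^{-1}g_1$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:iter}]
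Join the windows and undo the dilation. By \eqref{adm}, \eqref{bal} and \eqref{mean}, the triple $(\theta^*,R',F')$ satisfies the two equations in \eqref{sub} up to negligible errors.

By Lemma~\ref{lem:size}, each spatial derivative costs at most $T^{-1/2}\lambda^2$, and
\[
|\theta^*-\theta|\le T^{-3/4},\qquad |R'|+|F'|\le T^{-44}\lambda^{-2}.
\]
At the ends of each window, $\cH(\theta^*)$ equals the constant $\cH(\theta)+\cH(a\cos K\lambda x_1)$, which exceeds $\lambda^{-2}$. Inside the window its derivative is negligible. Apply Lemma~\ref{lem:trunc} with $T^2$ in place of $T$.

The constants in the construction depend only on the Bernstein bounds for $(\theta,R,F)$ and on the fixed orders of truncation. So the lower bound required of $T$ is absolute.
\end{proof}

\appendix
\section{Auxiliary analytic estimates}

\subsection{Multipliers acting on profiles}

\begin{lemma}\label{lem:wkb}
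Extend a frame $X$ by one or two angles $y$, and let $\varrho=O(1)$. On $\{\varrho>0\}$ assume that the coordinates of $X$ have gradients $O(k_0)$, that $\nabla y_1=O(k)$ and $|\nabla y_1|\asymp k$, and that $k_0\le hk$. For two angles assume also $k_0\le T^{-1/5}k$ and $\nabla y_2=\omega\nabla y_1+O(T^{-1/5}k)$.

Let $\Theta=\sum_{m\ne0}\Theta_me^{im\cdot y}=O(W)$ be supported in $\{\varrho\ge c\}$. Let $\mathsf p$ be homogeneous of degree $d$ and smooth away from $0$. Then
\[
\mathsf p(-i\nabla)\Theta\simeq\sum_{0<|m|\le T^{1/20}}e^{im\cdot y}P_m\Theta_m=O(k^dW),
\]
where the $P_m$ are differential operators on $X$. With $\kappa_m=\nabla(m\cdot y)$,
\begin{equation}\label{wkb}
P_m\Theta_m=\mathsf p(\kappa_m)\Theta_m-i\,\mathsf p'(\kappa_m)\cdot\nabla\Theta_m-\tfrac i2\dv[\mathsf p'(\kappa_m)]\,\Theta_m+O(k^{d-2}k_0^2W),
\end{equation}
and the errors decay rapidly in $m$. For the symbol $\mathsf p(\xi)e^{-x_3|\xi|}$ the bounds gain a factor $(1+kx_3)^{-2}$. For $\mathsf p=|\xi|^{-1}$, the sum is denoted $\mathcal K\Theta$, and $\av{\Theta\nabla^\perp\mathcal K\Theta}=O(k_0W^2/k)$.
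\end{lemma}

\begin{proof}
The modes $|m|>T^{1/20}$ are smaller than any power of $T$. For the others, $ck/|m|\le|\kappa_m|\le Ck|m|$. Each physical derivative of $\kappa_m$ or $\Theta_m$ costs $T^{o(1)}k_0$, which is at most $T^{-c}|\kappa_m|$.

Localize at the scale $(T^{o(1)}k_0)^{-1}$. By nonstationary phase, frequencies much smaller than $|\kappa_m|$ contribute negligibly. The standard expansion of a pseudodifferential operator on an oscillatory function \cite[Chapter VIII, \S7]{Ta} then gives, for a phase $\phi$ without critical points,
\[
e^{-i\phi}\mathsf p(-i\nabla)(fe^{i\phi})(x)\sim\sum_{\mathsf j}\frac{\partial^{\mathsf j}\mathsf p(\nabla\phi(x))}{\mathsf j!}\,(-i\partial_{x'})^{\mathsf j}\big(f(x')e^{i\rho(x,x')}\big)\Big|_{x'=x}.
\]
Here $\rho=\phi(x')-\phi(x)-\nabla\phi(x)\cdot(x'-x)$. The term of index $\mathsf j$ gains a factor $(k_0/|\kappa_m|)^{\lceil|\mathsf j|/2\rceil}$, and the remainder gains any prescribed power. The first terms give \eqref{wkb}.

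Powers of $|m|$ are absorbed by the decay of $\Theta_m$. This also yields the factor $(1+kx_3)^{-2}$. Derivatives in the frame coordinates or in the parameters cost fixed powers of $T$ in the remainder, and these are recovered by expanding further.

In $\av{\Theta\nabla^\perp\mathcal K\Theta}$, the leading term $\sum_mi\kappa_m^\perp|\Theta_m|^2/|\kappa_m|$ vanishes by oddness.
\end{proof}

\subsection{The linear control problem}

\begin{lemma}\label{lem:lin}
Let $\mathcal S$ be as in Lemma~\ref{lem:step}. There are an annulus $\mathcal A\subset\T^2$ and smooth functions $p\ge0$ and $q_1,\dots,q_M$ supported in it, with $p\not\equiv0$, such that the following holds for every small $r_0>0$ and some $c>0$.

For $s_*\in\mathcal S$ and $0\le r\le r_0$, put $s_{i,r}=s_*+LV$. Here $V=rq_i+r'p$, and $r'$ is the small root of $\av{s_*V}+\frac12\av{VLV}=0$.
\begin{enumerate}
\item[(a)] We have $s_{i,r}\ge c$ on $\mathcal A$, and $\max(|s_*|,\max_i|s_{i,r_0}|)\ge2c$ on $\T^2$.
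\item[(b)] Let $s=s_{i,r}$. Every smooth mean-zero $\varphi$ supported in $\{|s|\ge c\}$ is a finite sum
\begin{equation}\label{lin}
\varphi=D\Phi_0+\sum_j(f_jLg_j-g_jLf_j),\qquad f_j=\frac{D\Phi_j}s,\quad g_j=\frac{DG_j}s,
\end{equation}
with all controls supported in $\{|s|\ge c\}$. The $G_j$ do not depend on $\varphi$. The $\Phi_j$ are linear in $\varphi$, with a finite loss of derivatives. All of them depend smoothly on $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two cases are symmetric, up to replacing $\omega$ by $1/\omega$. So assume that the elements of $\mathcal S$ are positive on $\mathcal A=\{|y_1|\le5d\}$, with $d$ small. Along each line of direction $(1,\omega)$, the operator $L$ has the kernel $c_0t^{-4}$ off the diagonal. On functions of $y_1$ its kernel is $\mathsf k(t)=c_0\sum_n(t+2\pi n)^{-4}$.

(a) Take $p$ and the $q_i$ to be functions of $y_1$ supported in $(2d,3d)$, with the $q_i$ orthogonal to trigonometric polynomials of degree two. For fixed $y_1$ outside $(-5d,5d)$, the function $t\mapsto\mathsf k(y_1-t)$ is not such a polynomial on $(2d,3d)$, because its continuation has poles. By compactness, we can choose finitely many $q_i$ such that the $Lq_i$ have no common zero there. Since $|r'|\le Cr^2$, (a) follows for small $r_0$.

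(b) The functions $t\mapsto s(t,v+\omega t)$ on $(-d,d)$, for all $s=s_{i,r}$ and $v\in\T$, span a finite-dimensional space $\mathcal V$. Its elements extend holomorphically to $\mathbb C\setminus([2d,3d]+2\pi\mathbb Z)$. Let $\mathcal V^\perp$ be its annihilator in $C_c^\infty(-d,d)$.

If $q\in\mathcal V^\perp$ and $\mathsf b\in C^\infty(\T)$, then $\mathsf b(y_2-\omega y_1)q(y_1)$ has the form $D\Phi/s$, with $\Phi$ supported in $\mathcal A$. We obtain $\Phi$ by integrating along lines.

\emph{Reduction to $\mathcal A$.} Let $4d\le|y_1|\le\pi$. A nontrivial combination of $\mathsf k(y_1-t)$ and $\mathsf k'(y_1-t)$ has a pole at $t=y_1$, so it does not lie in $\mathcal V$. Hence the vectors $(Lq,DLq)(y_1)$, $q\in\mathcal V^\perp$, span $\R^2$. By compactness, there are finitely many $g_j\in\mathcal V^\perp$ and smooth $a_j(y_1)$ with
\[
\sum a_jLg_j=0,\qquad \sum a_jDLg_j=1\qquad\text{for }4d\le|y_1|\le\pi.
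\]
Let $\chi_0(y_1)$ vanish for $|y_1|\le4d$ and equal $1$ outside $\mathcal A$. Put $\Phi_j=-a_js\chi_0\varphi$. Then
\[
\sum f_jLg_j=D\Big(\sum\Phi_j\frac{Lg_j}s\Big)-\sum\Phi_jD\frac{Lg_j}s=\chi_0\varphi.
\]
After subtracting these brackets, which have zero mean, we may assume that $\varphi$ is supported in $\mathcal A$.

\emph{Functions supported in $\mathcal A$.} Put $I\varphi(v)=\int_{-5d}^{5d}\varphi(t,v+\omega t)\,dt$. If $I\varphi=0$, then $\varphi=D\Phi_0$ with $\Phi_0$ supported in $\mathcal A$. So it suffices to match $I\varphi$.

For $q,\tilde q\in\mathcal V^\perp$, take $f=e^{im(y_2-\omega y_1)}q(y_1)$ and $g=\tilde q(y_1)$. With $\mathsf z=e^{2\pi im\omega}$,
\[
I(fLg-gLf)=(1-\mathsf z)\,\mathsf m(\mathsf z)\,e^{imv},
\]
where
\[
\mathsf m(\mathsf z)=\iint\tilde q(t)q(t')\,\mathsf k_{\mathsf z}(t'-t)\,dt\,dt',\qquad
\mathsf k_{\mathsf z}(t)=c_0\sum_{n\ne0}\frac{1-\mathsf z^n}{1-\mathsf z}\,(t+2\pi n)^{-4}.
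\]
The terms with $n=0$ cancel by the symmetry of $L$. The function $\mathsf m$ is continuous on the whole unit circle.

For each $\mathsf z$ on the circle, some pair $(q,\tilde q)$ has $\mathsf m(\mathsf z)\ne0$. Otherwise the kernel $\mathsf k_{\mathsf z}(t'-t)$ would have finite rank on $(-d,d)^2$. This is impossible, since its translates have poles at the distinct points $t'=t-2\pi$.

By compactness, finitely many pairs satisfy $\sum_j|\mathsf m_j|^2\ge c$ on the circle. For these pairs take $f_j=\mathsf b_j(y_2-\omega y_1)q(y_1)$ and $g_j=\tilde q(y_1)$, where
\[
\widehat{\mathsf b_j}(m)=\frac{\overline{\mathsf m_j(\mathsf z)}\;\widehat{I\varphi}(m)}{(1-\mathsf z)\sum_l|\mathsf m_l(\mathsf z)|^2}\qquad(m\ne0).
\]
These functions are real. They are smooth, with a finite loss of derivatives, because $|1-\mathsf z|\ge c/|m|$. Since $I\varphi$ has zero mean, this finishes the proof.
\end{proof}

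\subsection{The work of the mean stress}

\begin{lemma}\label{lem:div}
Let $(\theta,R)$ be the dilated subsolution. Let $\cI=O(\iota)$, with $\iota\le1$ and $\partial_t\cI=O(1)$, vanish at $t=0$ and $t=\tau_0$. Put $\bar\theta=\theta+\cC\cI$ and
\[
Q[\cI]=\int_0^{\tau_0}\Big(\nabla\bar u:\big(\partial_t\cI+R+\mathsf M(\bar\theta)-\mathsf M(\theta)\big)-\nabla u:R\Big)dt.
\]
Then $Q[\cI]$ has zero mean, and $\nabla\Delta^{-1}Q[\cI]=O(\iota\tau_0)$.
\end{lemma}

\begin{proof}
The tensor in the inner parentheses is a Reynolds stress for $\bar\theta$. So $\int Q[\cI]\,dx$ is the increment of $\cH(\bar\theta)-\cH(\theta)$, which is zero. With $v=\bar u-u$, integration by parts in time gives
\[
Q[\cI]=\int_0^{\tau_0}\Big(-\partial_t\nabla u:\cI+\nabla v:(\partial_t\cI+R)+\nabla\bar u:\big(\mathsf M(\bar\theta)-\mathsf M(\theta)\big)\Big)dt.
\]

Split $\cI$ by a partition of unity into pieces supported in unit squares with centers $x_j$, and add the pieces one at a time. Put $d_j=1+\operatorname{dist}(x,x_j)$. Up to factors $T^{o(1)}$, the $j$th piece changes $\nabla v$ by at most $\iota d_j^{-5}$, and $\nabla\Upsilon_{\bar\theta}$ by at most the periodization of $\iota(d_j+x_3)^{-4}$. It therefore changes $\mathsf M(\bar\theta)$ by at most $\iota d_j^{-3}$.

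Thus $Q[\cI]=\sum_jQ_j$, where each $Q_j$ has zero mean and $|Q_j|\le T^{o(1)}\iota\tau_0d_j^{-3}$. It follows that $|\nabla\Delta^{-1}Q_j|\le T^{o(1)}\iota\tau_0d_j^{-2}$. Since $\sum_jd_j^{-2}\le C\log\lambda$, we obtain the pointwise bound, and \eqref{interp} gives the derivatives.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005).
\bibitem{AW} I. Akramov and E. Wiedemann, \emph{Renormalization of active scalar equations}, Nonlinear Anal. 179 (2019).
\bibitem{BCK} E. Bru\`e, M. Colombo and A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.
\bibitem{BJN} E. Bru\`e, R. Jin and Q.-H. Nguyen, \emph{Flexibility for the SQG equation with an $L^{4/3+}$ active scalar}, arXiv:2608.16641.
\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. 72 (2019).
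\bibitem{Ch} C. Cheverry, \emph{Cascade of phases in turbulent flows}, Bull. Soc. Math. France 134 (2006).
\bibitem{CET} P. Constantin, W. E and E. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).
\bibitem{CIN} P. Constantin, M. Ignatova and Q.-H. Nguyen, \emph{Weak solutions for inviscid SQG with Lorentz data}, arXiv:2607.24500.
\bibitem{CMT} P. Constantin, A. Majda and E. Tabak, \emph{Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}, Nonlinearity 7 (1994).
\bibitem{DGR} M. Dai, V. Giri and R.-O. Radu, \emph{An Onsager-type theorem for SQG}, arXiv:2407.02582.
\bibitem{DK} C. De Lellis and H. Kwon, \emph{On nonuniqueness of H\"older continuous globally dissipative Euler flows}, Anal. PDE 15 (2022).
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).
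\bibitem{DY} L. De Rosa and U. K. Yuzbasioglu, \emph{Hamiltonian compactness and dissipation for the generalized SQG equation in the inviscid limit}, arXiv:2604.19732.
\bibitem{GR} V. Giri and R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. 238 (2024).
\bibitem{Is} P. Isett, \emph{Nonuniqueness and existence of continuous, globally dissipative Euler flows}, Arch. Ration. Mech. Anal. 244 (2022).
\bibitem{IL} P. Isett and S. Looi, \emph{A proof of Onsager's conjecture for the SQG equation}, arXiv:2407.02578.
\bibitem{IM} P. Isett and A. Ma, \emph{A direct approach to nonuniqueness and failure of compactness for the SQG equation}, Nonlinearity 34 (2021).
\bibitem{IV} P. Isett and V. Vicol, \emph{H\"older continuous solutions of active scalar equations}, Ann. PDE 1 (2015).
\bibitem{MS} F. Mengual and M. Solera, \emph{Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations}, arXiv:2601.00331.
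\bibitem{Orr} W. M'F. Orr, \emph{The stability or instability of the steady motions of a perfect liquid and of a viscous liquid}, Proc. Roy. Irish Acad. Sect. A 27 (1907).
\bibitem{Res} S. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.
\bibitem{Sh} A. Shnirelman, \emph{On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1999).
\bibitem{Ta} M. Taylor, \emph{Pseudodifferential Operators}, Princeton University Press, 1981.
\end{thebibliography}

\end{document}
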